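\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\e{\epsilon}
\def\g{\gamma}
\def\G{\Gamma}
\def\a{\alpha}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}

\numberwithin{equation}{section}

\title{H\"older curves in fractal percolation of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fractal percolation is the random compact set obtained by repeatedly subdividing a cube and discarding subcubes at random. We prove that, in every dimension, this set contains H\"older curves as soon as it fails to be totally disconnected. The critical H\"older exponent is the reciprocal of the least Hausdorff dimension of a nondegenerate continuum in the set. The same method shows that a compact metric space with an expansive homeomorphism is either totally disconnected or contains an arc.
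\end{abstract}

\maketitle

\section{Introduction}

Fractal percolation, introduced by Mandelbrot \cite{Mandelbrot}, is the basic random counterpart of the attractor of an iterated function system. Fix integers $d,b\geq 2$ and a number $p\in(0,1)$. Divide $[0,1]^d$ into $b^d$ closed cubes of side $1/b$, keep each of them independently with probability $p$, and repeat the procedure inside every cube that was kept. The points that lie in a surviving cube of every generation form a random compact set $C$. We refer to \cite{KT} for a recent survey.

The topology of $C$ undergoes a phase transition, first established in the plane by Chayes, Chayes, and Durrett \cite{CCD}. The threshold
\[ p_c(d,b):=\inf\{p : \P(C\text{ contains a nondegenerate continuum})>0\} \]
lies in $(0,1)$, and Broman and Camia \cite{BC} proved that the infimum is attained in every dimension.

A continuum need not contain any arc, as the pseudo-arc shows. One is therefore led to ask whether the connected phase is also the phase in which $C$ contains curves. For attractors of finitely many contractions, connectedness is enough: a connected attractor is a curve by a theorem of Hata \cite{Hata}, and a H\"older curve by a theorem of Badger and Vellis \cite{BV}. Shaw and Vellis \cite{SV} showed that both statements fail for infinitely many contractions. They recovered them for systems in which a suitable curve, meeting all pieces of the first generation, is given in advance.

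For fractal percolation the answer is known in the plane. Meester \cite{Meester} proved that $C$ contains arcs with positive probability whenever $p\geq p_c(2,b)$. Broman, Camia, Joosten, and Meester \cite{BCJM} went further, showing that the nondegenerate components of $C$ are unions of H\"older curves with a common exponent, and that all curves in $C$ have Hausdorff dimension greater than $1$. See \cite{Chayes,BJJKP} for other results on the roughness of these curves.

If $d\geq 3$, then each two-dimensional face of the cube carries a copy of the planar model, which gives curves for $p\geq p_c(2,b)$. To our knowledge, it has remained open whether $C$ contains even one arc for every $p\geq p_c(d,b)$. The usual route to random curves is the criterion of Aizenman and Burchard \cite{AB}, which requires a bound on the probability that a shell is traversed many times. The bound used in \cite{BCJM} concerns planar interfaces, and we know of no substitute in higher dimensions.

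Our main result settles the question in all dimensions, including at the critical point, and determines the critical H\"older exponent.

\begin{theorem}\label{thm:perc}
Let $d,b\geq 2$ and $p_c(d,b)\leq p<1$. There exists a constant $s\in(1,d+\log_b p]$ such that the following hold almost surely on the event $C\neq\emptyset$.
\begin{enumerate}
\item Every nondegenerate continuum in $C$ has Hausdorff dimension at least $s$.
\item There is a nonconstant curve $\g:[0,1]\to C$ which is $\frac1\a$-H\"older for every $\a>s$.
\end{enumerate}
\end{theorem}

Thus the thresholds for continua, for arcs, and for H\"older curves coincide. By (1), no nonconstant curve in $C$ is $\frac1\a$-H\"older with $\a<s$, and by (2), some arc in $C$ has Hausdorff dimension exactly $s$. The matching of these two exponents appears to be new even for $d=2$.

The proof uses few features of the model. Let $X$ be a random closed subset of $\R^d$, and consider the following conditions.
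\begin{enumerate}
\item[(H1)] For each $z\in\Z^d$, the sets $X+z$ and $X$ have the same law.
\item[(H2)] There exists $R\in\N$ such that $X\cap A$ and $X\cap A'$ are independent whenever $A,A'$ are compact and $\dist(A,A')>R$.
\item[(H3)] There exists an integer $b\geq2$ such that $\P(bX\in\E)\leq\P(X\in\E)$ for every increasing event $\E$.
\end{enumerate}
The last condition holds if the dilated set $bX$ can be realized as a subset of a copy of $X$. For $\a\geq 1$ and $h\in(0,1]$ put
\[ \omega_\a(h):=h^{1/\a}\left(\log(e/h)\right)^{1-1/\a}. \]
An \emph{$\omega_\a$-curve} is a nonconstant map $\g:[0,1]\to\R^d$ such that, for some $H>0$, we have $|\g(\tau)-\g(\tau')|\leq H\omega_\a(|\tau-\tau'|)$ for all $\tau\neq\tau'$. Such a curve is $\frac{1}{\a'}$-H\"older for all $\a'>\a$, so its image has Hausdorff dimension at most $\a$.

\begin{theorem}\label{thm:general}
Suppose that $X$ satisfies \textup{(H1)--(H3)} and contains a nondegenerate continuum with positive probability. There exists a constant $s\in[1,d]$ such that the following hold almost surely.
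\begin{enumerate}
\item Every nondegenerate continuum in $X$ has Hausdorff dimension at least $s$.
\item The set $X$ contains an $\omega_s$-curve.
\end{enumerate}
\end{theorem}

We also show in Proposition \ref{prop:segment} that $s=1$ precisely when $X$ contains line segments. Besides fractal percolation, Theorem \ref{thm:general} covers random grid constructions with an arbitrary law and scale invariant Poissonian cutout sets.

The proof has a parallel in \cite{SV}. There, each piece of a curve is given an amount of time proportional to the total weight of its descendants, and H\"older continuity follows because a piece of size $r$ carries at least a multiple of $r^\a$ of the weight. The counterexample in \cite[Theorem 1.1(2)]{SV} rests on the converse observation that disjoint pieces consume disjoint intervals of time. Both observations have analogues here, but we have neither an initial curve nor contraction ratios from which to define weights. Instead, we weigh a piece by the number of microscopic steps that it contains. Let $T_k$ be a low quantile of the number of steps of size $b^{-k}$ needed to cross a fixed shell in $X$. By independence and scaling, every piece of size somewhat larger than $b^{-t}$ contains at least $T_{k-t}$ steps. On the other hand, volume alone gives $T_k\lesssim b^{dk}$, and this forces $T_{k-t}\gtrsim b^{-dt}T_k$ for infinitely many $k$ and all $t\leq k$. For these $k$, every piece receives enough time. No bound on the number of crossings of a shell is needed.

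Several ingredients have precedents. Normalization by quantiles of crossing lengths is familiar from Liouville first passage percolation \cite{DDDF} and from work on conformal loop ensembles \cite{Miller}. The selection of $k$ is an elementary relative of the lemma of Pliss \cite{Pliss}. Lemma \ref{lem:peierls} is a standard Peierls estimate, and hierarchical lower bounds for the dimension of random curves go back to \cite{AB}.

The argument also has a deterministic application. A homeomorphism $f$ of a compact metric space $(Z,\rho)$ is \emph{expansive} if there exists $\delta_0>0$ such that $\sup_{j\in\Z}\rho(f^j(x),f^j(y))>\delta_0$ whenever $x\neq y$. Ma\~n\'e \cite{Mane} proved that such a space is finite dimensional, and Kato and Mouron \cite{KM} proved that it cannot be a nondegenerate hereditarily indecomposable continuum. The latter is the closest result to the next theorem that we know. It follows from the theorem, since these continua contain no arcs.

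\begin{theorem}\label{thm:exp}
Let $f$ be an expansive homeomorphism of a compact metric space $Z$ that is not totally disconnected. Then $Z$ contains an arc. In fact, for each $\delta>0$ there is an arc $A\subset Z$ such that $\diam f^j(A)\leq\delta$ either for all $j\geq0$ or for all $j\leq 0$.
\end{theorem}

Our results concern the existence of curves and their optimal regularity. For $d\geq3$ we do not prove that every component of $C$ is path connected, or that a continuum joining two prescribed faces of the cube can be replaced by an arc. We also do not know whether $C$ contains a $\frac1s$-H\"older curve.

Theorem \ref{thm:general} is proved in Section \ref{sec:param} and Theorem \ref{thm:exp} in Section \ref{sec:exp}. Section \ref{sec:ex} contains examples and the proof of Theorem \ref{thm:perc}.

\subsection{Notation}
Unless stated otherwise, $\R^d$ carries the maximum norm $|\cdot|$, and $B(x,r)$ is the closed ball. We write $\lfloor x\rfloor\in\Z^d$ for the coordinatewise integer part of $x$. The \emph{cubes of generation $k$} are the sets $b^{-k}(z+[0,1]^d)$ with $z\in\Z^d$. An \emph{$\e$-chain of length $n$} is a sequence $x_0,\dots,x_n$ with $|x_i-x_{i-1}|\leq\e$ for all $i$.

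We use four standard facts about continua in metric spaces; see \cite{Nadler}.
\begin{enumerate}
\item[(C1)] Any two points of a continuum are joined in it by an $\e$-chain, for every $\e>0$.
\item[(C2)] If a continuum $\G$ is not contained in a given open ball, then every component of its intersection with the corresponding closed ball meets the bounding sphere.
\item[(C3)] A sequence of continua in a compact space has a subsequence that converges to a continuum in the Hausdorff distance.
\item[(C4)] The image of a nonconstant curve contains an arc.
\end{enumerate}

The space of closed subsets of $\R^d$ carries the Fell topology, and an \emph{event} is a Borel subset of this space. An event $\E$ is \emph{increasing} if $Y\in\E$ and $Y\subset Y'$ imply $Y'\in\E$. All events below are obtained from closed events by countable operations. In each case closedness follows from compactness, (C3), or the Arzel\`a--Ascoli theorem.

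\section{Parametrizations in random closed sets}\label{sec:param}

This section contains the proof of Theorem \ref{thm:general}. We begin with two deterministic lemmas, which will be used again in Section \ref{sec:exp}.

\subsection{Allocation of time}

The first lemma selects the scales at which we work.

\begin{lemma}\label{lem:scales}
Let $(T_k)_{k\geq0}$ be positive numbers, and let $\Lambda>1$ be such that $\liminf_{k\to\infty} T_k\Lambda^{-k}<\infty$. There exist $c\in(0,1]$ and an infinite set $\K\subset\N$ such that
\begin{equation}\label{eq:scales}
T_{k-t}\geq c\Lambda^{-t}T_k\qquad\text{for all $k\in\K$ and $0\leq t\leq k$.}
\end{equation}
\end{lemma}

\begin{proof}
Put $u_k=T_k\Lambda^{-k}$. We need $u_j\geq cu_k$ for $k\in\K$ and $j\leq k$. If $\inf_j u_j=0$, take $c=1$ and $\K=\{k:u_k=\min_{j\leq k}u_j\}$. Otherwise, fix $A>\liminf_j u_j$, and take $c=A^{-1}\inf_ju_j$ and $\K=\{k:u_k\leq A\}$.
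\end{proof}

The second lemma produces a curve by giving each piece of a finite sequence an amount of time proportional to its number of steps.

\begin{lemma}\label{lem:time}
Let $(T_k)_{k\geq 0}$ be positive integers tending to infinity, and suppose that \eqref{eq:scales} holds for an infinite set $\K$. Let $(Z,\rho)$ be a compact metric space and let $r>0$. For each integer $t\geq0$ let $a_t>0$ and let $\Delta_t\subset Z\times Z$ be closed, with $\sup_{\Delta_t}\rho\to0$ as $t\to\infty$. Assume that for each $k\in\K$ there are points $x^k_0,\dots,x^k_{n_k}\in Z$ with the following properties.
\begin{enumerate}
\item[(P1)] We have $n_k\leq T_k$ and $\rho(x^k_0,x^k_{n_k})\geq r$.
\item[(P2)] If $0\leq t\leq k$ and $|i-j|<a_tT_{k-t}$, then $(x^k_i,x^k_j)\in\Delta_t$.
\end{enumerate}
Then there exists a continuous $\g:[0,1]\to Z$ such that $\rho(\g(0),\g(1))\geq r$ and, for all $t\geq0$,
\begin{equation}\label{eq:time}
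(\g(\tau),\g(\tau'))\in\Delta_t\qquad\text{whenever}\quad|\tau-\tau'|<ca_t\Lambda^{-t}.
\end{equation}
\end{lemma}

\begin{proof}
For $k\in\K$ and $\tau\in[0,1]$ set
\[ i_k(\tau)=\min\{\lfloor\tau T_k\rfloor,n_k\}\qquad\text{and}\qquad\g_k(\tau)=x^k_{i_k(\tau)}. \]
By a diagonal argument we may shrink $\K$ so that $\g_k(\tau)$ converges to a point $\g(\tau)$ for each rational $\tau\in[0,1]$. By (P1), $\rho(\g(0),\g(1))\geq r$.

Fix $t$ and rationals $\tau,\tau'$ with $|\tau-\tau'|<ca_t\Lambda^{-t}$. Since $T_k\to\infty$, for all large $k\in\K$ we have
\[ |i_k(\tau)-i_k(\tau')|\leq|\tau-\tau'|T_k+1<ca_t\Lambda^{-t}T_k\leq a_tT_{k-t}. \]
By (P2) and the closedness of $\Delta_t$, \eqref{eq:time} holds for rational times. In particular $\g$ is uniformly continuous on the rationals. Its continuous extension to $[0,1]$ still satisfies \eqref{eq:time}.
\end{proof}

\subsection{Lengths of chains}

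Until the end of Section \ref{sec:param}, $X$ is as in Theorem \ref{thm:general}. Iterating (H3), we have $\P(b^tX\in\E)\leq\P(X\in\E)$ for all increasing $\E$ and all integers $t\geq0$.

A \emph{crossing continuum} is a continuum in $B(0,2)$ that meets both $B(0,1)$ and $\partial B(0,2)$. By (C2), if a continuum $\G$ of diameter at least $4$ meets $B(z,1)$, then $\G-z$ contains a crossing continuum. Hence there exist $t\geq0$ and $z\in\Z^d$ such that $b^tX-z$ contains a crossing continuum with positive probability. By (H3) and (H1),
\[ \theta:=\P(X\text{ contains a crossing continuum})>0. \]
Set $D=R+7$ and $\kappa=(2D^d)^{-1}$, and fix $\eta\in(0,\theta]$ so small that
\begin{equation}\label{eq:eta}
(2\sqrt\eta)^{2\kappa}\leq(3^de)^{-1}.
\end{equation}

Call an event $\E$ \emph{rare} if it is increasing, if membership of $Y$ in $\E$ depends only on $Y\cap B(0,3)$, and if $\P(X\in\E)\leq\eta$. A point $w\in\Z^d$ is \emph{$\E$-free in $Y$} if $Y-w\notin\E$. A subset of $\Z^d$ is \emph{spread} if its points are at mutual distance at least $D$. The balls $B(w,3)$ centered at the points of a spread set are at mutual distance greater than $R$.

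A \emph{lattice path} is a finite sequence of distinct points of $\Z^d$ in which consecutive points are at distance $1$. If $y_0,\dots,y_n$ is a $1$-chain, then so is $\lfloor y_0\rfloor,\dots,\lfloor y_n\rfloor$. Erasing loops from the latter gives a lattice path from $\lfloor y_0\rfloor$ to $\lfloor y_n\rfloor$, which we call the \emph{trace} of the chain. If $|y_n-y_0|\geq m$ for an integer $m$, then the trace has more than $m$ vertices.

\begin{lemma}\label{lem:peierls}
Let $\E$ be a rare event.
\begin{enumerate}
\item Let $t\geq0$ and $r,m\geq1$ be integers. Outside an event of probability at most $(3r)^de^{-m}$, every lattice path that starts in $B(0,r)$ and has at least $m$ vertices contains a spread set of at least $\kappa m$ vertices that are $\E$-free in $b^tX$.
\item Almost surely, for every nondegenerate continuum $\G\subset X$ there exists $\beta>0$ with the following property. For all large $t$, there is a spread set of at least $\beta b^t$ points $w$ such that $w$ is $\E$-free in $b^tX$ and $B(w,1)$ meets $b^t\G$.
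\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices to consider paths with exactly $m$ vertices. The failure of the conclusion is an increasing event for the set $b^tX$, so we may assume that $t=0$. Fix a path, and choose $q=\lceil m/D^d\rceil\geq2\kappa m$ of its vertices that are congruent modulo $D\Z^d$. They form a spread set. By (H1) and (H2), the corresponding events $\{X-w\in\E\}$ are independent and each has probability at most $\eta$. By \eqref{eq:eta}, the probability that at least half of them occur is at most
\[ 2^q\eta^{q/2}\leq(2\sqrt\eta)^{2\kappa m}\leq(3^de)^{-m}. \]
There are at most $(3r)^d3^{dm}$ paths to consider, and (1) follows.

For (2), fix $r\in\N$ and apply (1) with radius $rb^t$ and $m=\lfloor b^t/r\rfloor$. The error probabilities are summable in $t$. Hence, almost surely, for every $r$ the conclusion holds for all large $t$. Given $\G$, choose $r$ and $x,x'\in\G$ with $|x|\leq r$ and $|x-x'|\geq1/r$. Applying the conclusion to the trace of a $1$-chain in $b^t\G$ from $b^tx$ to $b^tx'$ gives (2) with $\beta=\kappa/(2r)$.
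\end{proof}

We now define the weights. For a closed set $Y$ and $k\geq0$, let $\ell_k(Y)$ be the least length of a $b^{-k}$-chain in $Y\cap B(0,3)$ that starts in $B(0,1)$ and ends at a point of norm at least $2$. If there is no such chain, set $\ell_k(Y)=\infty$. Clearly $\ell_k(Y)\geq b^k$.

If $Y$ contains a crossing continuum, then $\ell_k(Y)$ is finite by (C1). In a shortest chain, the points of even index are at mutual distance greater than $b^{-k}$, since otherwise the chain could be shortened. As $B(0,3)$ is the union of $(6b^k)^d$ cubes of side $b^{-k}$, it follows that $\ell_k(Y)\leq2(6b^k)^d$. Since $\eta\leq\theta$, the integer
\[ T_k:=\min\{n:\P(\ell_k(X)\leq n)\geq\eta\} \]
is well defined and satisfies
\begin{equation}\label{eq:volume}
b^k\leq T_k\leq2(6b^k)^d.
\end{equation}
By the minimality of $T_k$, the event $\{Y:\ell_k(Y)<T_k\}$ is rare.

The next lemma bounds from below the weight of every piece of a chain.

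\begin{lemma}\label{lem:weight}
Let $0\leq t\leq k$ and $m\geq4$ be integers. Outside an event of probability at most $(9b^t)^de^{-m}$, every $b^{-k}$-chain $x_0,\dots,x_n$ in $X$ with $|x_0|\leq3$ and $|x_n-x_0|\geq mb^{-t}$ satisfies $n\geq\kappa mT_{k-t}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:peierls}(1) with $\E=\{\ell_{k-t}<T_{k-t}\}$ and $r=3b^t$, and suppose that its conclusion holds. The points $y_i=b^tx_i$ form a $b^{-(k-t)}$-chain in $b^tX$ with $|y_n-y_0|\geq m$. Its trace contains a spread set $W$ of at least $\kappa m$ vertices that are $\E$-free in $b^tX$.

Fix $w\in W$. Some $y_i$ lies in $B(w,1)$. Since $m\geq4$, one of $y_0,y_n$ is at distance at least $2$ from $w$. Follow the chain from $y_i$ towards that endpoint, and stop at the first point whose distance from $w$ is at least $2$. This subchain lies in $B(w,3)$, and it has at least $T_{k-t}$ steps because $w$ is $\E$-free. The balls $B(w,3)$, $w\in W$, are disjoint, so these subchains have no step in common.
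\end{proof}

\subsection{H\"older parameterizations}

By \eqref{eq:volume}, the hypothesis of the following proposition holds with $\a=d$. This already proves that $X$ contains H\"older curves.

\begin{proposition}\label{prop:curve}
If $\a\geq1$ and $\liminf_{k\to\infty}T_kb^{-\a k}<\infty$, then $X$ almost surely contains an $\omega_\a$-curve.
\end{proposition}

\begin{proof}
Let $c$ and $\K$ be given by Lemma \ref{lem:scales} with $\Lambda=b^\a$. Fix an integer $\lambda\geq1/\kappa$ so large that
\[ \sum_{t=0}^\infty(9b^t)^de^{-\lambda(t+1)}\leq\frac\eta2. \]
For each $k$ there is an event $G_k$ of probability at least $\eta/2$ on which $\ell_k(X)\leq T_k$ and the conclusion of Lemma \ref{lem:weight} holds for all $0\leq t\leq k$ with $m=\lambda(t+1)$. On $G_k$, take a chain $x^k_0,\dots,x^k_{n_k}$ that realizes $\ell_k(X)$. It lies in $B(0,3)$, it has length $n_k\leq T_k$, and its endpoints are at distance at least $1$. Applying Lemma \ref{lem:weight} to its subchains, we get
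\[ |x^k_i-x^k_j|\leq\lambda(t+1)b^{-t}\qquad\text{whenever $t\leq k$ and $|i-j|<(t+1)T_{k-t}$.} \]

With probability at least $\eta/2$, the event $G_k$ occurs for infinitely many $k\in\K$. In that case we apply Lemma \ref{lem:time} to these $k$, with $Z=X\cap B(0,3)$, $a_t=t+1$, and $\Delta_t=\{(x,y):|x-y|\leq\lambda(t+1)b^{-t}\}$. We obtain a curve $\g:[0,1]\to X\cap B(0,3)$ such that $|\g(0)-\g(1)|\geq1$ and
\begin{equation}\label{eq:modulus}
|\g(\tau)-\g(\tau')|\leq\lambda(t+1)b^{-t}\qquad\text{whenever}\quad|\tau-\tau'|<c(t+1)b^{-\a t}.
\end{equation}

We claim that $\g$ is an $\omega_\a$-curve with constant $H=3\lambda b/c$. Let $h=|\tau-\tau'|>0$. If $h\geq c$, then $|\g(\tau)-\g(\tau')|\leq6\leq H\omega_\a(h)$. If $h<c$, let $t$ be the largest integer with $h<c(t+1)b^{-\a t}$. On the one hand, maximality gives
\[ b^{-t}\leq b\left(\frac{h}{c(t+1)}\right)^{1/\a}. \]
On the other hand, $h<(t+1)2^{-t}\leq2^{1-t/2}$, and so $t+1\leq3\log(e/h)$. By \eqref{eq:modulus},
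\[ |\g(\tau)-\g(\tau')|\leq\lambda bc^{-1/\a}h^{1/\a}(t+1)^{1-1/\a}\leq H\omega_\a(h), \]
which proves the claim.

Thus, with probability at least $\eta/2$, the set $X\cap B(0,3)$ contains an $\omega_\a$-curve with constant $H$ whose endpoints are at distance at least $1$. The translates of this event by the points of $D\Z^d$ are independent and equally likely. Almost surely one of them occurs.
\end{proof}

\subsection{Dimension of continua}

It remains to show that the same numbers $T_k$ bound from below the dimension of every continuum in $X$. Fix $k_0\in\N$ so large that $b^{k_0-1}\geq\kappa^{-2}$ and
\begin{equation}\label{eq:k0}
(9b^K)^d\exp(-\kappa b^{K-1})\leq\eta/2\qquad\text{for all }K\geq k_0.
\end{equation}

\begin{proposition}\label{prop:dim}
Let $k\geq1$ and $\sigma=(\log_bT_k)/(k+k_0)$. Almost surely, every nondegenerate continuum in $X$ has positive Hausdorff measure $\mathcal{H}^\sigma$.
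\end{proposition}

\begin{proof}
Set $K=k+k_0$, so that $b^{K\sigma}=T_k$. The \emph{cost} of a finite family $\mathscr U$ of cubes is $\sum_{Q\in\mathscr U}\side(Q)^\sigma$. For $n\geq0$, let $\E_n$ be the event that $Y$ contains a crossing continuum which is covered by a family of cubes of generations in $\{0,K,\dots,nK\}$ with cost less than $1$. These events are closed and increasing, they depend only on $Y\cap B(0,2)$, and $\E_n\subset\E_{n+1}$.

We show by induction that each $\E_n$ is rare. The event $\E_0$ is empty. Assume that $\E_n$ is rare, and put
\[ t_0=k_0-1\qquad\text{and}\qquad m_0=\lceil\kappa b^{t_0}T_k\rceil. \]
By \eqref{eq:volume}, $m_0\geq\kappa b^{K-1}$, and by the choice of $k_0$, $\kappa m_0\geq T_k$. By \eqref{eq:k0}, each of the following statements fails with probability at most $\eta/2$.
\begin{enumerate}
\item[(a)] Every $b^{-(K-1)}$-chain in $X$ that starts in $B(0,3)$ and has endpoints at distance at least $1$ has length at least $m_0$.
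\item[(b)] Every lattice path that starts in $B(0,b^K)$ and has at least $m_0$ vertices contains a spread set of at least $T_k$ vertices that are $\E_n$-free in $b^KX$.
\end{enumerate}
Indeed, (a) is Lemma \ref{lem:weight} with $(k,t,m)$ replaced by $(K-1,t_0,b^{t_0})$, and (b) is Lemma \ref{lem:peierls}(1). It is therefore enough to show that (a) and (b) imply $X\notin\E_{n+1}$.

Let $\G\subset X$ be a crossing continuum, and choose $x,x'\in\G$ with $|x|\leq1$ and $|x'|=2$. Let $w_0,\dots,w_M$ be the trace of a $1$-chain in $b^K\G$ from $b^Kx$ to $b^Kx'$. Choose $y_i\in b^K\G$ with $\lfloor y_i\rfloor=w_i$, taking $y_0=b^Kx$ and $y_M=b^Kx'$. Then $|y_i-y_{i-1}|<2\leq b$, so the points $b^{-K}y_i$ form a chain as in (a). Hence $M\geq m_0$. By (b), the trace contains a spread set $W$ of at least $T_k$ vertices that are $\E_n$-free in $b^KX$. Since $\diam(b^K\G)\geq4$, for each $w\in W$ there is a continuum $\G_w\subset b^K\G$ such that $\G_w-w$ is a crossing continuum.

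Now let $\mathscr U$ be a cover of $\G$ by cubes of generations in $\{0,K,\dots,(n+1)K\}$. If $\mathscr U$ contains a cube of generation $0$, its cost is at least $1$. Otherwise the cubes $b^KQ$, $Q\in\mathscr U$, have generations in $\{0,K,\dots,nK\}$. Since $w$ is $\E_n$-free, those among them that meet $\G_w$ have total cost at least $1$. They lie in $B(w,3)$, so no cube is counted for two points of $W$. Consequently
\[ b^{K\sigma}\sum_{Q\in\mathscr U}\side(Q)^\sigma\geq T_k=b^{K\sigma}. \]
In both cases the cost of $\mathscr U$ is at least $1$. Thus $X\notin\E_{n+1}$, and the induction is complete.

It follows that $\E_\infty=\bigcup_n\E_n$ is rare. If $Y\notin\E_\infty$, then every crossing continuum $\G\subset Y$ has $\mathcal H^\sigma(\G)>0$. Otherwise, by compactness, $\G$ would have finite covers by sets of diameters $\delta_i\in(0,1)$ with $\sum_i\delta_i^\sigma$ arbitrarily small. The $i$-th set is covered by $2^d$ cubes whose generation is a multiple of $K$ and whose side is at most $b^K\delta_i$. This would give covers of arbitrarily small cost.

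Finally, apply Lemma \ref{lem:peierls}(2) to $\E_\infty$. Almost surely, for every nondegenerate continuum $\G\subset X$ there exist $t$ and $w$ such that $b^t\G-w$ contains a crossing continuum and $b^tX-w\notin\E_\infty$. Hence $\mathcal H^\sigma(\G)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Define
\[ s:=\sup_{k\geq1}\frac{\log_bT_k}{k+k_0}. \]
By \eqref{eq:volume}, $1\leq s<\infty$. Part (1) follows from Proposition \ref{prop:dim}, applied to all $k$. By the definition of $s$ we have $T_kb^{-sk}\leq b^{sk_0}$ for all $k\geq1$, so part (2) follows from Proposition \ref{prop:curve} with $\a=s$. Since $X$ contains a nondegenerate continuum, (1) implies that $s\leq d$.
\end{proof}

The proof also shows that $s=\lim_{k\to\infty}k^{-1}\log_bT_k$. The upper limit is at most $s$ by definition. If the lower limit were smaller than some $\a<s$, then Proposition \ref{prop:curve} would give a nondegenerate continuum of dimension at most $\a$, contradicting part (1).

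We close the section by identifying the case $s=1$.

\begin{proposition}\label{prop:segment}
The constant $s$ in Theorem \ref{thm:general} equals $1$ if and only if $X$ contains a nondegenerate line segment with positive probability.
\end{proposition}

\begin{proof}
If $X$ contains a segment with positive probability, then $s=1$ by part (1) of the theorem. Suppose that $X$ almost surely contains no segment. Since $\omega_1$-curves are Lipschitz, it suffices to show that $X$ almost surely contains no nonconstant rectifiable curve.

The \emph{excess} of a rectifiable curve is its Euclidean length minus the Euclidean distance between its endpoints. It is at least the sum of the excesses of any finite family of nonoverlapping subcurves. Let $\mathcal S_\e$ be the event that $Y$ contains a curve in $B(0,2)$, joining $B(0,1)$ to $\partial B(0,2)$, with excess at most $\e$. By the Arzel\`a--Ascoli theorem and the lower semicontinuity of length, $\mathcal S_\e$ is closed, and every $Y\in\bigcap_{\e>0}\mathcal S_\e$ contains a segment. Hence $\mathcal S_\e$ is rare for some $\e>0$.

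Assume that the conclusion of Lemma \ref{lem:peierls}(2) holds for $\mathcal S_\e$, and let $\g:[0,1]\to X$ be nonconstant and rectifiable. Let $\beta$ be the constant for its image. For large $t$, each of the points $w$ given by the lemma yields an interval on which $b^t\g-w$ joins $B(0,1)$ to $\partial B(0,2)$ inside $B(0,2)$, in one direction or the other. We obtain at least $\beta b^t$ disjoint intervals, on each of which $\g$ has excess greater than $\e b^{-t}$.

By the definition of length, finitely many points, say $N$, divide $[0,1]$ into intervals on which $\g$ has total excess less than $\beta\e/2$. At most $N$ of the previous intervals contain one of these points. Therefore $(\beta b^t-N)\e b^{-t}<\beta\e/2$ for all large $t$, which is impossible.
\end{proof}

\section{Parametrizations in expansive systems}\label{sec:exp}

Here we prove Theorem \ref{thm:exp}. Iteration of $f$ takes the place of dilation, and a minimum takes the place of the quantile. Call a set $A\subset Z$ \emph{$\delta$-stable} if $\diam f^j(A)\leq\delta$ for all $j\geq0$, and \emph{$\delta$-unstable} if the same holds for all $j\leq0$. The first step is due to Ma\~n\'e \cite{Mane}; we include its short proof.

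\begin{lemma}\label{lem:mane}
For each $\delta>0$, the space $Z$ contains a nondegenerate continuum that is $\delta$-stable or $\delta$-unstable.
\end{lemma}

\begin{proof}
Suppose that no nondegenerate continuum is $\delta$-stable. By (C2), there are nondegenerate continua $\G_i\subset Z$ with $\diam\G_i\to0$. Choose $n_i\geq0$ with $\diam f^{n_i}(\G_i)>\delta$. Apply (C2) to a ball of radius $\delta/2$, centered on $\G_i$, in the metric $\max_{0\leq j\leq n_i}\rho(f^j(x),f^j(y))$. This gives a continuum $\G_i'\subset\G_i$ with
\[ \delta/2\leq\max_{0\leq j\leq n_i}\diam f^j(\G_i')\leq\delta. \]
Let the maximum be attained at $j=m_i$. Since $\diam\G_i'\to0$ and each iterate of $f$ is uniformly continuous, $m_i\to\infty$. By (C3), a subsequence of $f^{m_i}(\G_i')$ converges to a continuum. It is $\delta$-unstable and has diameter at least $\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
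We may assume that $\delta\leq\delta_0$. By Lemma \ref{lem:mane}, after replacing $f$ by $f^{-1}$ if necessary, there is a $\delta$-unstable continuum $\G$ of diameter $r\in(0,\delta]$. For $t\geq0$ define
\[ \Delta_t=\{(x,y)\in Z\times Z:\rho(f^j(x),f^j(y))\leq\delta\text{ for all integers }j\leq t\}. \]
These compact sets decrease to the diagonal by expansivity, so $\sup_{\Delta_t}\rho\to0$. Let $T_k$ be the least $n$ for which there exist $x_0,\dots,x_n\in Z$ with $\rho(x_0,x_n)\geq r$ and $(x_{i-1},x_i)\in\Delta_k$ for all $i$. Since $\sup_{\Delta_k}\rho\to0$, we have $T_k\to\infty$.

To bound $T_k$ from above, cover $Z$ by $\Lambda\geq2$ open sets $U_1,\dots,U_\Lambda$ of diameter at most $\delta$. The $\Lambda^k$ sets
\[ \G\cap f^{-1}(U_{i_1})\cap\dots\cap f^{-k}(U_{i_k}) \]
form an open cover of $\G$. Since $\G$ is $\delta$-unstable, any two points in one of these sets form a pair in $\Delta_k$. By connectedness, two points of $\G$ at distance $r$ are joined by a sequence of distinct members of the cover in which consecutive members intersect. Hence $T_k\leq\Lambda^k$. Let $c$ and $\K$ be given by Lemma \ref{lem:scales}.

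For $k\in\K$, take a sequence $x_0,\dots,x_{T_k}$ that realizes $T_k$. It satisfies (P1), and we claim that it satisfies (P2) with $a_t=1$. Let $0\leq t\leq k$, let $0\leq i'-i<T_{k-t}$, and let $j\leq t$ be an integer. Consecutive terms of $f^j(x_i),\dots,f^j(x_{i'})$ form pairs in $\Delta_{k-j}\subset\Delta_{k-t}$. By the minimality of $T_{k-t}$,
\[ \rho(f^j(x_i),f^j(x_{i'}))<r\leq\delta. \]
As $j\leq t$ was arbitrary, $(x_i,x_{i'})\in\Delta_t$, and the claim follows.

Lemma \ref{lem:time} now gives a nonconstant curve $\g:[0,1]\to Z$ such that $(\g(\tau),\g(\tau'))\in\Delta_t$ whenever $|\tau-\tau'|<c\Lambda^{-t}$. Choose an interval of length less than $c$ on which $\g$ is not constant. Its image is $\delta$-unstable, by the case $t=0$, and it contains an arc by (C4).
\end{proof}

If $\sup_{\Delta_t}\rho$ decays exponentially in $t$, then the curve $\g$ is H\"older continuous. This is the case, for small $\delta$, when $Z$ is a compact hyperbolic set of a diffeomorphism \cite[\S6.4]{KH}. In particular, every compact invariant set of an Anosov diffeomorphism is either totally disconnected or contains a nonconstant H\"older curve.

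\section{Examples of random sets}\label{sec:ex}

We give three classes of sets to which Theorem \ref{thm:general} applies. Theorem \ref{thm:perc} is deduced in \textsection\ref{sec:perc}, cutout sets are treated in \textsection\ref{sec:poisson}, and a deterministic class appears in \textsection\ref{sec:torus}.

\subsection{Fractal percolation}\label{sec:perc}

Let $(C_z)_{z\in\Z^d}$ be independent copies of $C$, and set
\[ X=\bigcup_{z\in\Z^d}(z+C_z). \]
Then (H1) holds, and (H2) holds with $R=1$. The set $bX$ is obtained by placing independent copies of $C$ in a random collection of unit cubes, namely the dilates of the cubes kept in the first generation. Filling the remaining unit cubes with further independent copies produces a copy of $X$. This proves (H3).

\begin{lemma}\label{lem:nosegment}
If $p<1$, then $X$ almost surely contains no nondegenerate line segment.
\end{lemma}

\begin{proof}
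A segment in $X$ is covered by finitely many of the closed sets $z+C_z$, and one of them must contain a subsegment. So it suffices to show, for fixed $\delta>0$, that $C$ almost surely contains no segment of diameter $\delta$. We may assume that the decision to keep or discard has been made independently for every cube of every generation, whether or not its ancestors survive.

Suppose that $C$ contains such a segment, and let $k$ be large. There exist $u,v\in b^{-k}\Z^d\cap[0,1]^d$ such that $|u-v|\geq\delta/2$ and every point of $[u,v]$ is within $b^{-k}$ of $C$. For each pair $u,v$ at distance at least $\delta/2$, fix $M=\lfloor\delta b^k/12\rfloor$ points of $[u,v]$ at mutual distance at least $6b^{-k}$. For each of these points $x$, one of the at most $4^d$ cubes of generation $k$ that meet $B(x,b^{-k})$ must be kept. These $M$ families of cubes are disjoint. The probability in question is therefore at most
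\[ (b^k+1)^{2d}\left(1-(1-p)^{4^d}\right)^M, \]
which tends to $0$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perc}]
By monotonicity in $p$, and by \cite{BC} when $p=p_c(d,b)$, the set $C$ contains a nondegenerate continuum with positive probability. Let $s$ be given by Theorem \ref{thm:general} for $X$. Part (1) follows from $C_0\subset X$, and $s>1$ by Proposition \ref{prop:segment} and Lemma \ref{lem:nosegment}.

Almost surely there is an $\omega_s$-curve $\g$ in $X$. Its image $\G$ is covered by finitely many closed sets $z+C_z$, so one of them has nonempty interior relative to $\G$. Thus there is an open ball $U$ such that $\emptyset\neq U\cap\G\subset z+C_z$ and $\G\not\subset U$. On the closure of a component of $\g^{-1}(U)$, the map $\g$ is nonconstant and takes values in $z+C_z$. After an affine change of parameter, this restriction is an $\omega_s$-curve. Hence
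\[ q:=\P(C\text{ contains no $\omega_s$-curve})<1. \]

Let $N_n$ be the number of surviving cubes of generation $n$. Given the first $n$ generations, $C$ is a union of $N_n$ independent rescaled copies of itself. Therefore $q\leq\mathbb E[q^{N_n}]$. The Galton--Watson process $(N_n)$ almost surely either dies out or tends to infinity, and it dies out exactly when $C=\emptyset$. Letting $n\to\infty$ gives $q\leq\P(C=\emptyset)$, which proves (2).

Finally, $\mathbb E[N_n]=(b^dp)^n$. For every $\sigma>d+\log_bp$ it follows that $\sum_nN_nb^{-n\sigma}<\infty$ almost surely, so $\mathcal H^\sigma(C)=0$. Together with (1), this gives $s\leq d+\log_bp$.
\end{proof}

Independence among the $b^d$ children of a cube played no role in the verification of (H1)--(H3) or in the proof of (1) and (2). These two conclusions therefore hold, with some $s\in[1,d]$, when the set of children kept in each cube is drawn independently from an arbitrary fixed law, provided that the limit set contains a nondegenerate continuum with positive probability.

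\subsection{Poissonian cutout sets}\label{sec:poisson}

Fix a nonempty open set $U\subset B(0,1)$ and $\lambda>0$. Let $\Pi$ be a Poisson process on $\R^d\times(0,1]$ with intensity $\lambda r^{-d-1}\,dx\,dr$, and define
\[ X=\R^d\setminus\bigcup_{(x,r)\in\Pi}(x+rU). \]
When $U$ is a Euclidean ball, this is the vacant set of the scale invariant Boolean model; its connectivity is studied in \cite{BC}. Condition (H1) is clear, and (H2) holds with $R=2$. The intensity is invariant under $(x,r)\mapsto(2x,2r)$, so $2X$ is the set defined in the same way by a Poisson process on $\R^d\times(0,2]$. Discarding the points with $r>1$ enlarges $2X$ to a copy of $X$, which proves (H3). Hence, for every $\lambda$, the set $X$ is either almost surely totally disconnected or satisfies both conclusions of Theorem \ref{thm:general}. The same holds if the points of $\Pi$ carry independent, identically distributed shapes $U\subset B(0,1)$.

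\subsection{Invariant sets on the torus}\label{sec:torus}

Let $E\subset\R^d/\Z^d$ be a closed set that is mapped into itself by multiplication by an integer $b\geq2$, and let $X$ be its preimage in $\R^d$. Then $X$ is $\Z^d$-periodic and $bX\subset X$, so the deterministic set $X$ satisfies (H1)--(H3). If $E$ is not totally disconnected, then the least Hausdorff dimension $s$ of a nondegenerate continuum in $X$ is attained by the image of an $\omega_s$-curve. By Proposition \ref{prop:segment}, either $X$ contains a line segment or $s>1$.

\end{document}
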